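# The Erdős–Graham odd cycle function grows polynomially

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L(k)$ be the least integer such that every $k$-edge-colouring of $K_{2^k+1}$ contains a monochromatic odd cycle of length at most $L(k)$. Erdős and Graham asked how $L(k)$ grows. The best known lower bound was subpolynomial and the best known upper bound was exponential. We prove that $k^{0.43}/30\le L(k)\le 700k^2$. We also improve the lower bound on the Shannon capacity of complements of long odd cycles.

## 1. Introduction

The edges of $K_{2^k}$ can be split into $k$ bipartite graphs, but those of $K_{2^k+1}$ cannot. Erdős and Graham [5] asked how short a monochromatic odd cycle is forced in the second case. This is Problem 75 in Chung's list [3] and Problem 609 at erdosproblems.com. The previous results are as follows.

* Day and Johnson [4] proved that $L(k)$ is unbounded, with $L(k)\ge 2^{\sqrt{2\log_2k-O(1)}}$.
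* Girão and Hunter [6] proved $L(k)\le 2^k/k^{1-o(1)}$.
* Janzer and Yip [8] proved $L(k)=O(k^{3/2}2^{k/2})$ using the Lovász theta function. They also explained why submultiplicative graph parameters cannot do substantially better.

Luo and Xu [10] record the first and third bounds as the best known in September 2026. We improve both and show that $L(k)=k^{\Theta(1)}$.

**Theorem 1.** For every $k\ge1$,
$$\tfrac1{30}\,k^{\log_52}\le L(k)\le 700\,k^2,\qquad\text{where }\log_52=0.4306\ldots$$

This determines $\log L(k)$ up to a constant factor. We do not determine the exact exponent.

The methods also apply to zero-error codes. Write $\alpha$ for the independence number, $\boxtimes$ for the strong product and $\Theta(G)$ for the Shannon capacity of $G$. Let $\kappa(n)$ be the least $k$ with $\alpha(\overline{C}_{2n+1}^{\,\boxtimes k})>2^k$. Bohman and Holzman [1] proved $\kappa(n)\le2^{n-1}$. Zhu [15] improved this to $\exp(O(\log^2n))$, by a construction equivalent to that of [4]. In the other direction, the theta function [9] gives only $\kappa(n)=\Omega(\log n)$.

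**Theorem 2.** For every $n\ge1$,
$$\frac{n-2}{18}<\kappa(n)\le 12525\,n^{\log_25}.$$
Consequently $\Theta(\overline C_{2n+1})\ge 2+2^{-O(n^{\log_25})}$.

The previous capacity bound was $2+2^{-\exp(O(\log^2n))}$ [15].

### The ideas and their sources

To construct a large independent set in $C_7^{\boxtimes5}$, Polak and Schrijver [13] first leave the target graph. They take a linear code generated by a geometric progression over a much larger alphabet, which satisfies a slightly different separation condition. They then round it to the target alphabet and repair the damage.

Our lower bound takes up the idea of leaving the target graph, and otherwise resembles this plan in outline. The linear structure comes from iterating
$$(M,y)\longmapsto M\cdot(1,2)+y\cdot(2,-1).$$
For integers $M,y$, this map parametrises the lift to $\mathbb Z^2$ of the geometric-progression code $\{t(1,2):t\in\mathbb Z_5\}$. With $y\in\{0,1\}$ it is the Day–Johnson step, in Zhu's formulation, and it lengthens a cycle by an additive constant. We let $y$ range over a long interval and relax the separation condition. Each step then gains a constant *factor*. Only at the end do we return to a binary alphabet, by rounding Hamming weights and repairing with partial sums.

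The upper bound also relaxes and repairs. We use tensor products of representations, as Lovász does [9], but count dimensions, as in the Haemers bound and its fractional version [7, 2]. We insist that the dimension ratio be exactly $2$, allow orthogonality to fail slightly, and bound the correction. Two standard tools enter: Clifford matrices, as used by Tsirelson [14], and the exponential random shifts of Miller, Peng and Xu [11]. All proofs are self-contained.

## 2. The lower bound

Put $p=\log_25$.

### 2.1 Relaxed codes

A *system* has finitely many indices $b$. Each index has the following data:

* a finite integer interval $J_b$ with at least two elements;
* a real function $M_b$ on $X=\prod_cJ_c$, any two values of which differ by an integer;
* an integer *slope* $\theta_b\ge1$ and a real *radius* $R_b\ge\frac12$.

We require two conditions.

**(Sep)** Any two distinct points of $X$ can be named $x,x'$ so that, for some $b$,
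$$D:=x'_b-x_b\ge1\qquad\text{and}\qquad-1-\theta_b(D-1)\le M_b(x')-M_b(x)\le1 .$$
We then say that $b$ *separates* the two points.

**(Root)** For every $x\in X$ there is an index $b$ such that either

* $M_b(x)\ge R_b$ and $x_b<\max J_b$, or
* $M_b(x)\le-R_b$ and $x_b>\min J_b$.

The *cost* of $b$ is $s_b=\theta_b(|J_b|-1)$.

The *initial system* has one index, with $J=\{0,1\}$, $M(x)=\frac12-x$, $\theta=1$ and $R=\frac12$. It satisfies both conditions.

**Lemma 3 (splitting).** In any system, an index of radius $R$ and cost $s$ can be replaced by two indices, one of radius $2R$ and cost $5s$, and one of radius $3R/2$ and cost at most $20R$. All other radii and costs are unchanged.

*Proof.* Let the index be $b$, with function $M$ and slope $\theta$. Keep all the old intervals, and add an index $c$ whose variable $y$ ranges over the integers in $[-\lceil R/2\rceil,\lceil R/2\rceil]$. Set
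$$\begin{aligned}
M_b(x,y)&=M(x)+2y,&\theta_b&=5\theta,&R_b&=2R,\\
M_c(x,y)&=2M(x)-y,&\theta_c&=5,&R_c&=3R/2 .
\end{aligned}$$
The other functions ignore $y$. The cost of $c$ is $10\lceil R/2\rceil\le20R$, since $R\ge\frac12$.

We check (Sep) for distinct points $(x,y)$ and $(x',y')$. Put $m=y'-y$. Note that $c$ separates two points if, in passing from one to the other, $y$ increases by some $\mu\ge1$ and the increment of $M_c$ lies in $[4-5\mu,1]$.

If $x=x'$, we may assume $m\ge1$. The increment of $M_c$ is $-m\in[4-5m,1]$, as required. If an old index other than $b$ separated $x$ and $x'$, it still does so. In the remaining case we may assume
$$D=x'_b-x_b\ge1,\qquad-1-A\le\delta\le1,$$
where $A=\theta(D-1)\ge0$ and $\delta=M(x')-M(x)$ are integers. If $-1-5A\le\delta+2m\le1$, then $b$ still separates the points. Otherwise one of the following holds.

*Case 1: $\delta+2m\ge2$.* Then $m\ge1$ and $2-2m\le\delta\le1$. The increment of $M_c$ satisfies
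$$4-5m\le2\delta-m\le1,$$
so $c$ separates the points.

*Case 2: $\delta+2m\le-2-5A$.* Put $\mu=-m$. Then $2\mu\ge\delta+2+5A\ge1+4A$, so $\mu\ge1+2A$ by integrality. Take the points in the opposite order. Now $y$ increases by $\mu$, and the increment of $M_c$ is $-2\delta-\mu$. Using $-1-A\le\delta\le2\mu-2$, we obtain
$$4-5\mu\le-2\delta-\mu\le2+2A-\mu\le1 .$$
Again $c$ separates the points.

For (Root), we need only consider points $(x,y)$ for which the old witness for $x$ was $b$. Suppose $M(x)\ge R$ and $x_b<\max J_b$; the other case is symmetric. If $y\ge R/2$, then $M_b(x,y)\ge2R$, so $b$ is a witness. If $y<R/2$, then $y<\max J_c$ and $M_c(x,y)>3R/2$, so $c$ is a witness. ∎

**Lemma 4.** For every real $h\ge1$ there is a system with all radii at least $h$ and total cost at most $12525\,h^p$.

*Proof.* Start with the initial system, and split indices of radius less than $h$ for as long as any exist. Both new radii are at least $3/2$ times the old one, so the process ends. All final radii lie in $[h,2h)$.

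Consider the potential
$$\Phi=\sum_b\frac{s_b+1000R_b}{R_b^{\,p}},$$
which initially equals $2505$. We have $2^p=5$ and $(3/2)^p>2.55$. A split therefore replaces the term $(s+1000R)/R^p$ by at most
$$\frac{5s+2000R}{5R^p}+\frac{1520R}{2.55\,R^p}\le\frac{s+1000R}{R^p}.$$
So $\Phi$ never increases. At the end, $\sum_bs_b\le(2h)^p\,\Phi\le12525\,h^p$. ∎

### 2.2 Rounding and repair

**Lemma 5.** Suppose a system has total cost $k$ and all radii at least $h$. Then there are functions $a_1,\dots,a_k:\{\pm1\}^k\to\mathbb R$ with these properties.

1. For all $u\ne u'$ there is an $i$ with $u_i\ne u'_i$ and $|a_i(u)-a_i(u')|\le1$.
2. For every $u$ there is an $i$ with $u_i\,a_i(u)\le-h$.

*Proof.* Index the $k$ positions by pairs $(b,j)$ with $1\le j\le s_b$. Let $w_b(u)$ be the number of entries $+1$ in block $b$ of $u$. Define a point $x(u)\in X$ and the required functions by
$$x_b(u)=\min J_b+\Big\lfloor\frac{w_b(u)}{\theta_b}\Big\rfloor,\qquad a_{b,j}(u)=M_b(x(u))+\sum_{l<j}u_{b,l}.$$

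(1) Suppose first that $x(u)=x(u')$. Take a block $b$ in which the words differ, and the first position $j$ in that block where they do. Then $a_{b,j}(u)=a_{b,j}(u')$.

Otherwise apply (Sep), naming the words so that $x=x(u)$ and $x'=x(u')$. Put $A=\theta_b(D-1)$ and $\delta=M_b(x')-M_b(x)$. Since $-1-A\le\delta\le1$, there is an integer $q\in[0,A]$ with $|\delta+2q|\le1$. Consider
$$t_j=\tfrac12\sum_{l\le j}(u'_{b,l}-u_{b,l}).$$
This sequence starts at $t_0=0$, has steps in $\{0,\pm1\}$, and ends at $w_b(u')-w_b(u)\ge A+1$. Hence $t_{j-1}=q$ and $t_j=q+1$ for some $j$. For this $j$ we have $u_{b,j}\ne u'_{b,j}$ and
$$a_{b,j}(u')-a_{b,j}(u)=\delta+2q\in[-1,1].$$

(2) Apply (Root) to $x(u)$. In the first alternative, block $b$ contains an entry $-1$. At the first such position $j$ we have $a_{b,j}(u)=M_b(x(u))+j-1\ge h$. In the second alternative, the block contains an entry $+1$, and at the first such position $a_{b,j}(u)\le-h$. ∎

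### 2.3 The colouring

Take the vertex set $\{\pm1\}^k\cup\{o\}$. Give each edge $uu'$ a colour $i$ as in Lemma 5(1), and each edge $ou$ a colour $i$ as in Lemma 5(2).

Every edge of colour $i$ that avoids $o$ changes the $i$th letter. An odd cycle of colour $i$ therefore passes through $o$, and the two neighbours of $o$ on the cycle have opposite $i$th letters. One of them has $a_i\ge h$ and the other has $a_i\le-h$. Along the rest of the cycle, $a_i$ changes by at most $1$ per edge. So the cycle has length at least $2h+2$.

The function $L$ is nondecreasing. Indeed, given a $k$-colouring of $K_{2^k+1}$, take two copies, join them in a new colour, and delete one vertex. Lemmas 4 and 5 thus give
$$L(k)\ge2h+2\qquad\text{whenever }h\ge1\text{ and }k\ge12525\,h^p .$$
Since $12525^{1/p}<60$, we get $L(k)\ge k^{1/p}/30$ for $k\ge12525$. For smaller $k$ this follows from $L(k)\ge3$. This proves the lower bound in Theorem 1.

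## 3. A robust dimension argument

A *chart* of a graph $G$ on a finite set $V$ is a function $g:V\to\mathbb Z$ such that

* $|g(x)-g(y)|\le2$ for every edge $xy$, and
* the *domain* $W=\{x:g(x)\ge-1\}$ induces a bipartite subgraph.

**Proposition 6.** Let $G_1,\dots,G_k$ be graphs on $V$ whose union is complete, and let $\rho>0$. Suppose each $G_i$ has a finite family of charts, and let $m_i(x)$ be the number of these whose domain contains $x$. Assume that

* **(a)** for every $i$ and $x$, some chart $g$ in the family of $G_i$ has $g(x)\ge\rho$;
* **(b)** for every $x$, we have $\sum_im_i(x)\le\rho/9$.

Then $|V|\le2^k$.

### 3.1 Kernels

A *kernel* is a real symmetric block matrix $H=(H(x,y))_{x,y\in V}$ whose blocks are square and of equal size. It *vanishes on* $G$ if $H(x,y)=0$ for every edge $xy$ of $G$. For kernels with possibly different block sizes, define
$$(H\odot H')(x,y)=H(x,y)\otimes H'(x,y).$$
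We write $\succeq$ for the positive semidefinite order. We say that $B$ *dominates* $H$ if $B+H\succeq0$ and $B-H\succeq0$. A positive semidefinite kernel dominates itself, and domination is preserved by sums.

Domination is also preserved by $\odot$. Indeed, if $B$ dominates $H$ and $B'$ dominates $H'$, then
$$B\otimes B'\pm H\otimes H'=\tfrac12\big[(B+H)\otimes(B'\pm H')+(B-H)\otimes(B'\mp H')\big]\succeq0,$$
and $B\odot B'\pm H\odot H'$ is a principal submatrix of this matrix.

**Lemma 7.** Suppose $G$ has charts $g_1,\dots,g_t$ with $\max_cg_c(x)\ge\rho>0$ for every $x$. Let $m(x)$ count the domains containing $x$. Then, for some $d$, there are kernels $P,Q,A$ with $d\times d$ blocks such that:

1. $P\succeq0$ and $\operatorname{rank}P\le2d$;
2. $Q$ and $A$ vanish on $G$;
3. $Q(x,x)=I$ and $A(x,x)=\varepsilon(x)I$, where $0\le\varepsilon(x)\le3m(x)/\rho$;
4. $A$ dominates $P-Q$.

*Proof.* **Step 1: scalar kernels.** Let $W_c$ be the domain of $g_c$, and fix a proper colouring $\sigma_c:W_c\to\{\pm1\}$. Put $f_c(x)=\sigma_c(x)\max\{g_c(x),0\}$ on $W_c$, and $f_c(x)=0$ elsewhere. Define
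$$S_c(x,y)=\begin{cases}f_c(x)+f_c(y)&\text{if }x,y\in W_c,\ \sigma_c(x)\ne\sigma_c(y),\ |g_c(x)-g_c(y)|\le2,\\0&\text{otherwise.}\end{cases}$$
Then $S_c(x,x)=0$, and
$$S_c(x,y)=f_c(x)+f_c(y)\quad\text{for every edge }xy.\tag{1}$$
This is clear when both ends lie in $W_c$. If $y\notin W_c$, then $g_c(y)\le-2$ and so $g_c(x)\le0$, which makes both sides zero.

Partition $W_c$ into classes according to the value of the pair $(\sigma_c,g_c)$. Let $N_c$ be the incidence matrix with rows indexed by these classes and columns by $V$. Put $D_c=N_c^{\mathsf T}N_c$. The classes are independent sets, so $D_c$ vanishes on $G$. Its diagonal is the indicator of $W_c$.

We can write $S_c=N_c^{\mathsf T}\widetilde S_cN_c$, where $\widetilde S_c$ is a symmetric matrix indexed by the classes. Each row of $\widetilde S_c$ has absolute sum at most $2+1+0+1+2=6$, so $\widetilde S_c$ has operator norm at most $6$. Hence
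$$6D_c\text{ dominates }S_c.\tag{2}$$

**Step 2: subspaces of exactly half the dimension.** Put $2d=2^t$ and
$$\gamma_c=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(c-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes I_2^{\otimes(t-c)}\qquad(1\le c\le t).$$
These matrices are symmetric and traceless. They square to $I$ and anticommute in pairs. Let
$$F_x=\sum_cf_c(x)\gamma_c,\qquad r_x=\Big(\sum_cf_c(x)^2\Big)^{1/2}\ge\rho .$$
Then $F_x^2=r_x^2I$ and $\operatorname{tr}F_x=0$. So the eigenvalue $r_x$ of $F_x$ has multiplicity exactly $d$. Let $U_x$ be a $2d\times d$ matrix whose columns are an orthonormal basis of this eigenspace. Define
$$P(x,y)=U_x^{\mathsf T}U_y,\qquad\Gamma_c(x,y)=U_x^{\mathsf T}\gamma_cU_y .$$
The kernel $P$ is a Gram matrix of vectors in $\mathbb R^{2d}$, which gives property 1. Also $P(x,x)=I$. Since $I\pm\gamma_c\succeq0$, the kernel $P$ dominates $\Gamma_c$. Evaluating $U_x^{\mathsf T}(F_x+F_y)U_y$ in two ways gives
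$$(r_x+r_y)P(x,y)=\sum_c\big(f_c(x)+f_c(y)\big)\Gamma_c(x,y).\tag{3}$$

**Step 3: the correction.** The scalar kernel
$$C(x,y)=\frac1{r_x+r_y}=\int_0^\infty e^{-sr_x}e^{-sr_y}\,ds$$
is positive semidefinite. Set
$$E=\sum_cC\odot S_c\odot\Gamma_c,\qquad Q=P-E,\qquad A=6\sum_cC\odot D_c\odot P .$$
By (1) and (3), $E$ agrees with $P$ on every edge, so $Q$ vanishes on $G$. So does $A$, because every $D_c$ does. On the diagonal, $E(x,x)=0$ and $A(x,x)=(3m(x)/r_x)I$. This gives properties 2 and 3. Finally, $A$ dominates $E$, by (2) and the rules for sums and products above. ∎

### 3.2 Proof of Proposition 6

Apply Lemma 7 to each $G_i$, obtaining $d_i,P_i,Q_i,A_i$ and $\varepsilon_i$. By (b), $\sum_i\varepsilon_i(x)\le\frac13$ for every $x$.

Put $B_i=Q_i+2A_i$. This kernel vanishes on $G_i$. Property 4 gives $A_i\succeq0$ and $Q_i+A_i\succeq P_i\succeq0$. It follows that $B_i$ dominates both $P_i$ and $Q_i$.

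Every pair of distinct vertices is an edge of some $G_i$. So a $\odot$-product of $k$ kernels, the $i$th of which vanishes on $G_i$, is block diagonal. In particular, $Q_1\odot\dots\odot Q_k=I$. Writing $\mathbf P=P_1\odot\dots\odot P_k$ and telescoping, we obtain
$$\mathbf P-I=\sum_iP_1\odot\dots\odot P_{i-1}\odot(P_i-Q_i)\odot Q_{i+1}\odot\dots\odot Q_k .$$
This is dominated by
$$\sum_iB_1\odot\dots\odot B_{i-1}\odot A_i\odot B_{i+1}\odot\dots\odot B_k .$$
The last kernel is block diagonal. Its block at $x$ is the identity multiplied by
$$\sum_i\varepsilon_i(x)\prod_{j\ne i}\big(1+2\varepsilon_j(x)\big)\le\tfrac13e^{2/3}<1 .$$
Hence $\mathbf P$ is positive definite, and its rank is $|V|\prod_id_i$.

On the other hand, $\mathbf P$ is a principal submatrix of $P_1\otimes\dots\otimes P_k$, which has rank at most $\prod_i2d_i$. Therefore $|V|\le2^k$. ∎

## 4. The upper bound

Let $|V|=2^k+1$. Suppose that the colour classes $G_1,\dots,G_k$ of a colouring of the complete graph on $V$ have no odd cycle of length at most $700k^2$. We construct charts that contradict Proposition 6.

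Every ball of radius at most $341k^2$ in $G_i$ induces a bipartite graph. Otherwise some edge would join two vertices at equal distance from the centre. This would give an odd closed walk, and hence an odd cycle, of length at most $682k^2+1$.

Put
$$\rho=36k,\qquad\beta=\frac1{152k},\qquad\text{so that }\beta(\rho+2)\le\tfrac14 .$$
For each colour $i$ and each $c\in V$, independently choose an exponential random variable $T_{i,c}$ of rate $\beta$. Write $\operatorname{dist}_i$ for the distance in $G_i$, which is infinite between different components. Define
$$h_{i,c}(x)=\lfloor T_{i,c}\rfloor-\operatorname{dist}_i(c,x),\qquad H_i(x)=\max_ch_{i,c}(x)\ge0,$$
$$g_{i,c}(x)=\max\{-2,\ \rho+h_{i,c}(x)-H_i(x)\}.$$
The function $g_{i,c}$ is integer-valued and changes by at most $2$ along each edge of $G_i$. Also $\max_cg_{i,c}(x)=\rho$, which gives (a). Let $m_i(x)\ge1$ be the number of $c$ with $g_{i,c}(x)\ge-1$.

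The following order-statistics estimate is essentially from [12].

**Lemma 8.** For all $i$, $x$ and $j\ge2$, we have $\Pr[m_i(x)\ge j]\le4^{-(j-1)}$.

*Proof.* For $c$ in the component of $x$ in $G_i$, put $Y_c=T_{i,c}-\operatorname{dist}_i(c,x)$. We may assume that this component has at least $j$ vertices. Almost surely the $Y_c$ are distinct. If $g_{i,c}(x)\ge-1$, then
$$Y_c\ge H_i(x)-\rho-1>\max_{c'}Y_{c'}-\rho-2 .$$
So $m_i(x)\ge j$ implies that the $j-1$ largest values are all less than $y+\rho+2$, where $y$ is the $j$th largest value.

Condition on the set $J$ of indices of the $j-1$ largest values, and on all $Y_c$ with $c\notin J$. This determines $y$. The variables $Y_c$ with $c\in J$ are now independent, each conditioned only to exceed $y$. By memorylessness, each is distributed as $\max\{y,-\operatorname{dist}_i(c,x)\}$ plus an exponential variable of rate $\beta$. Each is therefore less than $y+\rho+2$ with probability at most $\beta(\rho+2)\le\frac14$. ∎

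By Lemma 8,
$$\mathbb E\,2^{m_i(x)}=2+\sum_{j\ge2}2^{j-1}\Pr[m_i(x)\ge j]\le3 .$$
For fixed $x$, the variables $m_1(x),\dots,m_k(x)$ are independent. Markov's inequality and a union bound give
$$\Pr\Big[\sum_im_i(x)>4k\text{ for some }x\Big]\le2^{k+1}\cdot\frac{3^k}{2^{4k+1}}\le\frac38 .$$
Moreover,
$$\Pr\big[T_{i,c}>304k^2\text{ for some }i,c\big]\le k(2^k+1)e^{-2k}\le3e^{-2}<\frac12 .$$

Fix an outcome in which neither event occurs. Then (b) holds, because $4k=\rho/9$. If $g_{i,c}(x)\ge-1$, then, since $H_i(x)\ge0$,
$$\operatorname{dist}_i(c,x)\le T_{i,c}+\rho+1\le341k^2 .$$
So the domain of $g_{i,c}$ induces a bipartite subgraph of $G_i$, and $g_{i,c}$ is a chart. Proposition 6 now gives $|V|\le2^k$, a contradiction. This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

A subset of $\mathbb Z_{2n+1}^k$ is independent in $\overline C_{2n+1}^{\,\boxtimes k}$ exactly when any two of its words differ by $\pm1$ in some coordinate.

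**The lower bound on $\kappa(n)$.** Let $V$ be such a set, and suppose $1\le k\le(n-2)/18$. Let $G_i$ join the words whose $i$th coordinates differ by $\pm1$. For $v\in\{0,n\}$, put
$$g_{i,v}(x)=2\operatorname{dist}_{C_{2n+1}}(x_i,v)-2 .$$
This is a chart of $G_i$, since its domain $\{x:x_i\ne v\}$ maps homomorphically to a path. Every vertex of the cycle is at distance at least $n/2$ from $0$ or from $n$. So (a) holds with $\rho=n-2$. Also $\sum_im_i(x)\le2k\le\rho/9$. Proposition 6 gives $|V|\le2^k$.

**The upper bound on $\kappa(n)$.** Take the colouring of Section 2.3 with $h=n$. It uses $k\le12525\,n^p$ colours. We map each colour class $G_i$ homomorphically to $C_{2n+1}$.

Let $S$ be the set of neighbours $u$ of $o$ in $G_i$ with $u_i=-1$. Put $\ell(u)=1+\operatorname{dist}_{G_i-o}(S,u)$. When finite, $\ell(u)$ is odd if $u_i=-1$ and even if $u_i=+1$. Define
$$\varphi_i(o)=0,\qquad\varphi_i(u)=\begin{cases}\min\{\ell(u),2n-1\}&\text{if }u_i=-1,\\\min\{\ell(u),2n\}&\text{if }u_i=+1.\end{cases}$$
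The set $S$ maps to $1$. The other neighbours of $o$ have $a_i\le-n$, whereas $a_i\ge n$ on $S$. They therefore have $\ell>2n$ and map to $2n$.

On an edge of $G_i-o$, the two values of $\ell$ are consecutive or both infinite. If both are at most $2n$, then $\varphi_i=\ell$ at both ends. Otherwise both are at least $2n$, and the ends map to $2n-1$ and $2n$. So $\varphi_i$ is a homomorphism.

Every pair of vertices has some colour. Hence the $2^k+1$ words $(\varphi_1(v),\dots,\varphi_k(v))$ pairwise differ by $\pm1$ in some coordinate. This gives $\kappa(n)\le k$, and
$$\Theta(\overline C_{2n+1})\ge(2^k+1)^{1/k}=2+\Omega(2^{-k}/k).\qquad∎$$
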